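\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tM}{\tilde M}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[The Bethe--Sommerfeld conjecture in nonpositive curvature]{The Bethe--Sommerfeld conjecture for nonpositively curved manifolds with a Euclidean factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed manifold of nonpositive curvature and dimension $n\geq2$ whose universal cover is $\R^k\times X$, where $k\geq1$ and $X$ contains no flat plane. We show that for every smooth real potential $V$ on $M$, the spectrum of $-\Delta+V$ on the universal cover contains a half-line. When $X$ is a point this is the Bethe--Sommerfeld conjecture, proved by Parnovski \cite{Par}. The new cases include $\R^k\times\mathbb{H}^d$ for all $k\geq 1$ and $d\geq2$. The proof shows that waves of frequency $\lambda$ leave any compact set and stay away for times up to any power of $\lambda$. This uses an estimate of Nekhoroshev type for the exchange of momentum between the two factors, and the Gromov hyperbolicity of $X$. The Hadamard parametrix then gives a complete expansion of the spectral function, and its first two terms rule out a gap.
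\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq2$ with nonpositive sectional curvature. Write its universal cover as
\[
\tM=\R^k\times X,
\]
where $\R^k$ is the Euclidean de Rham factor and $X$ may be a point. Given a real $V\in C^\infty(M)$, we lift it to $\tM$ and consider the periodic Schr\"odinger operator $H=-\Delta+V$ on $L^2(\tM)$. Adding a constant only translates the spectrum $\sigma(H)$, so we assume $V\geq1$ and put $P=\sqrt H$. By a flat plane we mean an isometrically embedded copy of $\R^2$. Our main result is the following.

\begin{theorem}\label{main}
Suppose that $k\geq1$ and that $X$ contains no flat plane. Then there is an $E_0$ such that
\[
[E_0,\infty)\subset\sigma(H).
\]
\end{theorem}

The potential need not split along the two factors, and $M$ need not be a Riemannian product. Here are two special cases.

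\begin{corollary}
The spectrum of $H$ contains a half-line if either

1. $k\geq1$ and $X$ has negative curvature, for instance $\tM=\R^k\times\mathbb{H}^d$; or

2. $n=3$ and $\pi_1(M)$ has an infinite normal abelian subgroup.
\end{corollary}

In the second case $k\geq1$ by \cite{Eb}, so $X$ is a point or a nonflat surface.

We deduce Theorem \ref{main} from an expansion of the spectral function $e(\lambda;p,q)$, the kernel of $\one_{[0,\lambda]}(P)$. Let $u_0(p,q)=(\det g_{ij}(q))^{-1/4}$, in normal coordinates centered at $p$, and let
\begin{equation}\label{transport}
u_{j+1}(p,q)=u_0(p,q)\int_0^1 s^j\,u_0(p,q_s)^{-1}\big((\Delta-V)u_j(p,\cdot)\big)(q_s)\,ds
\end{equation}
be the Hadamard coefficients. Here $q_s$, $0\leq s\leq1$, is the geodesic from $p$ to $q$.

\begin{theorem}\label{spectral}
Under the hypotheses of Theorem \ref{main}, if $r=d(p,q)>0$ then
\begin{equation}\label{expansion}
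e(\lambda;p,q)\sim(2\pi)^{-n/2}\sum_{j\geq0}2^{-j}u_j(p,q)\Big(\frac\lambda r\Big)^{\frac n2-j}J_{\frac n2-j}(\lambda r),\qquad\lambda\to\infty,
\end{equation}
uniformly on compact subsets of $\{p\neq q\}$.
\end{theorem}

For $\tM=\R^n$, Theorem \ref{main} is the conjecture of Bethe and Sommerfeld; see \cite{Ku} for its history. It was proved for $n=2$ by Popov and Skriganov \cite{PoS} and by Dahlberg and Trubowitz \cite{DT}, for $n=3$ by Skriganov \cite{Sk}, and for $n\leq4$ by Helffer and Mohamed \cite{HM}. Parnovski \cite{Par} proved it for all dimensions and lattices. Later Parnovski and Sobolev \cite{PS2} and Ivrii \cite{Iv2} allowed more general operators. The proofs in \cite{Par,PS2,Iv2} follow individual eigenvalues of the Floquet fibers of $H$.

When the deck group is not virtually abelian there is no such reduction to fibers with discrete spectrum. Br\"uning and Sunada \cite{BS} showed that if the group has the Kadison property, then gaps cannot accumulate at a finite energy. For such groups Theorem \ref{main} therefore says that there are finitely many gaps. Lled\'o and Post \cite{LP} constructed coverings with arbitrarily many gaps. The extension of the Bethe--Sommerfeld conjecture to general coverings was proposed by Marcolli and Mathai \cite{MM,Ma}. We know of no earlier result covering a nonflat case of Theorem \ref{main}, apart from potentials for which the variables separate. We do not settle the conjecture for all nonpositively curved manifolds, since the proof uses both hypotheses of the theorem.

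On $\R^n$, Parnovski and Shterenberg \cite{PSh} obtained complete expansions of the spectral function on the diagonal, and off the diagonal for generic directions of $p-q$. Ivrii \cite{Iv1} obtained the diagonal expansion by showing that momentum is almost conserved, so that waves do not return, for polynomially long times. The flat case of Proposition \ref{noreturn} below is essentially his; see also \cite[Theorem D.1]{GE}. Theorem \ref{spectral} has no restriction on the direction. This matters because we need it in lattice directions, which are the most resonant ones.

The criterion we use to exclude a gap is that of \cite{DT,HM}, restated with a von Neumann trace. The comparison of a lattice vector with its double, including the second term of the Bessel function, is taken from \cite{PS1}. The use of the Hadamard parametrix on the universal cover goes back to B\'erard \cite{Be}. The new difficulty is that $V$ can transfer momentum between $\R^k$ and $X$. A wave might then slow down in one factor, turn around there, and come back. We show in Section 3 that this does not happen within polynomial time. The geometric lemma used there is a variant of those of Nekhoroshev \cite{Ne} and Bourgain \cite{Bo}; compare \cite{BL}.

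\section{Set up of the proof of the gap theorem}

We write points of $\tM$ as $p=(z,x)$ and denote the deck group by $\Gamma$. By a theorem of Eberlein \cite{Eb}, the translations $(z,x)\mapsto(z+\ell,x)$ that belong to $\Gamma$ form a lattice $\Lambda\subset\R^k$ of rank $k$. Each element of $\Gamma$ is the product of an isometry of $\R^k$ and an isometry of $X$. The linear parts of the former preserve $\Lambda$, so they form a finite group. Replacing $M$ by a finite cover does not change $H$. We may thus assume that $\Gamma$ acts on $\R^k$ by translations, and then $\Lambda$ is central in $\Gamma$.

The action of $\Gamma$ on $X$ is cocompact, so $X$ has bounded geometry. By the flat plane theorem \cite[III.H.1.5]{BH}, $X$ is Gromov hyperbolic. That is, for some $\delta_0\geq0$ and all $x_1,\dots,x_4\in X$,
\begin{equation}\label{four}
d(x_1,x_2)+d(x_3,x_4)\leq\max\{d(x_1,x_3)+d(x_2,x_4),\ d(x_1,x_4)+d(x_2,x_3)\}+2\delta_0.
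\end{equation}

Put
\[
D=-i\nabla_z,\qquad A=-\Delta_X,\qquad H_0=|D|^2+A,
\]
so that $H=H_0+V$. For operators, $O(\lambda^{-\infty})$ refers to the norm on $L^2(\tM)$. We shall use the standard bound
\begin{equation}\label{crude}
e(\mu;p,p)\lesssim\mu^n,\qquad\mu\geq1.
\end{equation}
Fix $\psi\in C_0^\infty((\frac12,2))$ with $0\leq\psi\leq1$ and $\psi=1$ on $[\frac34,\frac54]$. Most of the paper is devoted to the following estimate.

\begin{proposition}\label{noreturn}
For every compact $K\subset\tM$ there is a $T_0\geq1$ such that, for all $L,N$ and all large $\lambda$,
\[
\big|\big(e^{-itP}\psi(P/\lambda)\big)(p,q)\big|\leq C_{K,L,N}\,\lambda^{-N},\qquad p,q\in K,\quad T_0\leq|t|\leq\lambda^L.
\]
\end{proposition}

The link with gaps is the next lemma. Let $M_0$ be a bounded fundamental domain for $\Gamma$, and write $p+\ell=(z+\ell,x)$.

\begin{lemma}\label{trace}
If $\lambda>0$ and $\lambda^2\notin\sigma(H)$, then
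\begin{equation}\label{vanish}
\int_{M_0}e(\lambda;p+\ell,p)\,dp=0\qquad\text{for all }\ell\in\Lambda\setminus\{0\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the algebra of bounded operators on $L^2(\tM)$ that commute with $\Gamma$, and let $\tau$ be its trace \cite{At}. The translation $T_\ell f(p)=f(p+\ell)$ lies in the center of $\mathcal N$, because $\ell$ is central in $\Gamma$.

For $\theta\in\R^k$ the operator
\[
H_\theta=e^{-i\theta\cdot z}He^{i\theta\cdot z}=H+2\theta\cdot D+|\theta|^2
\]
commutes with $\Gamma$ and has the same spectrum as $H$. Its spectral projection $\Pi_\theta\in\mathcal N$ below $\lambda^2$ has finite trace. It is a Riesz integral over a fixed contour, and $D$ is $H$-bounded, so $\Pi_\theta$ is norm continuous in $\theta$. For $\theta'$ near $\theta$, the operator $G=\Pi_{\theta'}\Pi_\theta+(1-\Pi_{\theta'})(1-\Pi_\theta)$ is invertible in $\mathcal N$, and $\Pi_{\theta'}=G\Pi_\theta G^{-1}$. Hence $\tau(T_\ell\Pi_\theta)$ does not depend on $\theta$. On the other hand,
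\[
\tau(T_\ell\Pi_\theta)=\int_{M_0}\Pi_\theta(p+\ell,p)\,dp=e^{-i\theta\cdot\ell}\int_{M_0}e(\lambda;p+\ell,p)\,dp.
\]
This proves \eqref{vanish}.
\end{proof}

The leading term of \eqref{expansion} has size $\lambda^{(n-1)/2}$. A Tauberian argument using times up to $T$ leaves an error of order $\lambda^{n-1}/T$. This is why Proposition \ref{noreturn} has to reach high powers of $\lambda$.

\section{Almost conservation of the momenta}

The operators $D$ and $\sqrt A$ commute. For a Borel subset $S$ of
\[
Y=\{(\xi,\nu):\xi\in\R^k,\ \nu\geq0\},
\]
let $\one_S$ denote their joint spectral projection. In this section we prove the following.

\begin{proposition}\label{confine}
Fix $0<\delta<1$ and $L>0$. Let $F,F'\subset Y$ be closed sets, which may depend on $\lambda$, such that
\begin{equation}\label{apart}
|\xi-\xi'|+\nu+\nu'>\lambda^\delta\big(1+\min(\nu,\nu')\big)\quad\text{for all }(\xi,\nu)\in F,\ (\xi',\nu')\in F'.
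\end{equation}
Then $\one_{F'}\,e^{-itP}\psi(P/\lambda)\,\one_F=O(\lambda^{-\infty})$, uniformly for $|t|\leq\lambda^L$.
\end{proposition}

Let $\Lambda^*=\{m\in\R^k:m\cdot\Lambda\subset2\pi\Z\}$. We have
\[
V(z,x)=\sum_{m\in\Lambda^*}V_m(x)e^{im\cdot z},
\]
where $\|V_m\|_{C^j(X)}$ decreases rapidly in $m$ for each $j$. Give $Y$ the distance
\[
d_*\big((\xi,\nu),(\xi',\nu')\big)=\begin{cases}\max(|\xi-\xi'|,|\nu-\nu'|),&\xi-\xi'\in\Lambda^*,\\ \infty,&\text{otherwise.}\end{cases}
\]
The first lemma says that $V$ has short range for this distance.

\begin{lemma}\label{short}
If $S,S'\subset Y$ are Borel, $S\subset\{\nu\leq3\lambda\}$ and $d_*(S,S')\geq\sigma\geq1$, then
\[
\|\one_{S'}V\one_S\|\leq C_N\lambda\sigma^{-N}\qquad\text{for every }N.
\]
\end{lemma}

\begin{proof}
Let $W$ be a function on $X$ with bounded derivatives of all orders. For $a\geq0$ consider
\[
T=\one_{[a+\sigma,\infty)}(\sqrt A)\,W\,\one_{[0,a]}(\sqrt A).
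\]
Since $\|AT\|\geq(a+\sigma)^2\|T\|$ and $\|TA\|\leq a^2\|T\|$, we have $\|T\|\leq\|[A,T]\|/(\sigma(a+\sigma))$. We apply this $N$ times. The $N$-fold commutator of $A$ with $W$ is a differential operator of order at most $N$. By elliptic regularity its norm on the range of $\one_{[0,a]}(\sqrt A)$ is at most $C_N\|W\|_{C^{2N}}(1+a)^N$. Therefore
\[
\|T\|\leq C_N\|W\|_{C^{2N}}\,\sigma^{-N}.
\]

Now let $J\subset[0,3\lambda]$ and $J'\subset[0,\infty)$ be at distance at least $\sigma$. Cut $J$ into $O(\lambda)$ pieces of diameter at most $1$. For each piece, apply the last bound to the part of $J'$ on its right, and the adjoint bound to the part on its left. This gives
\begin{equation}\label{JJ}
\|\one_{J'}(\sqrt A)W\one_J(\sqrt A)\|\leq C_N\lambda\|W\|_{C^{2N}}\,\sigma^{-N}.
\end{equation}

The terms of $V$ with $|m|\geq\sigma$ have total norm $O(\sigma^{-N})$. After a Fourier transform in $z$, a term with $|m|<\sigma$ maps the fiber over $\xi$ to the fiber over $\xi+m$ by multiplication with $V_m$. The slice of $S$ over $\xi$ and the slice of $S'$ over $\xi+m$ are $\sigma$ apart. We apply \eqref{JJ} and sum over $m$.
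\end{proof}

From now on let $\omega=\lambda^{\delta/(k^2+2)}$, with $\lambda$ large. For $E\in[\lambda^2/5,5\lambda^2]$ define
\[
\Sigma=\big\{(\xi,\nu)\in Y:\big||\xi|^2+\nu^2-E\big|\leq\omega\big\},\qquad\Sigma^+=\{y\in Y:d_*(y,\Sigma)<\omega/4\},
\]
and let $\Pi=\one_{[E-1,E+1]}(H)$. All estimates below are uniform in $E$.

\begin{lemma}\label{shell}
$\Pi=\one_{\Sigma^+}\Pi+O(\lambda^{-\infty})$.
\end{lemma}

\begin{proof}
Fix $N$ and put $\sigma=\omega/4N$. Let $Z_0=Y\setminus\Sigma$ and $Z_j=\{d_*(\cdot,\Sigma)\geq j\sigma\}$ for $1\leq j\leq N$, and set $a_j=\|\one_{Z_j}\Pi\|$. We have
\[
(H_0-E)\one_{Z_j}\Pi=\one_{Z_j}\Pi(H-E)\Pi-\one_{Z_j}V\Pi.
\]
The left side has norm at least $\omega a_j$. The sets $Z_j$ and $Y\setminus Z_{j-1}$ are $\sigma$ apart, so Lemma \ref{short} gives
\[
\omega a_j\leq a_j+\|V\|_\infty a_{j-1}+O(\lambda^{-\infty}).
\]
As $a_0\leq1$, we obtain $a_N\lesssim\omega^{-N}$. Finally $Z_N=Y\setminus\Sigma^+$, and $N$ is arbitrary.
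\end{proof}

A \emph{chain} is a finite sequence of points of $\Sigma$ in which consecutive points are at $d_*$-distance at most $\omega$. The proof of the next lemma is given at the end of the section.

\begin{lemma}\label{chain}
If $(\xi_j,\nu_j)$, $0\leq j\leq J$, is a chain, then
\[
|\xi_J-\xi_0|+\nu_0+\nu_J\leq C\omega^{k^2}\big(\omega+\min(\nu_0,\nu_J)\big),
\]
where $C$ depends only on $\Lambda$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{confine}]
Let $S$ be the set of endpoints of chains that start within $d_*$-distance $\omega$ of $F$. Put $S^+=\{d_*(\cdot,S)<\omega/2\}$. These sets are $\sigma$-compact, hence Borel. By construction, and by Lemma \ref{chain} together with \eqref{apart},
\begin{equation}\label{inclusions}
F\cap\Sigma^+\subset S^+,\qquad F'\cap S^+=\emptyset.
\end{equation}

Let $Q=\one_{S^+}$. The sets $S$ and $\Sigma\setminus S$ are at least $\omega$ apart. Thus $\Sigma^+\cap S^+$ is at least $\omega/4$ away from $Y\setminus S^+$, and $\Sigma^+\setminus S^+$ is at least $\omega/4$ away from $S^+$. Since $Q$ commutes with $H_0$, Lemma \ref{short} gives
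\[
[H,Q]\one_{\Sigma^+}=(1-Q)V\one_{\Sigma^+\cap S^+}-QV\one_{\Sigma^+\setminus S^+}=O(\lambda^{-\infty}).
\]
The commutator $[H,Q]=[V,Q]$ is bounded, so $[H,Q]\Pi=O(\lambda^{-\infty})$ by Lemma \ref{shell}. Duhamel's formula then gives $[e^{isH},Q]\Pi=O(|s|\lambda^{-\infty})$. By Fourier inversion and taking adjoints,
\begin{equation}\label{comm}
[f(H),Q]\Pi=O(\lambda^{-\infty}),\qquad\Pi[f(H),Q]=O(\lambda^{-\infty}),
\end{equation}
whenever $f\in C_0^\infty((E-1,E+1))$ has $C^3$ norm bounded by a fixed power of $\lambda$.

Choose $\varphi\in C_0^\infty((-1,1))$ with $\sum_{E\in\Z}\varphi(s-E)^2=1$. Put
\[
\varphi_E(s)=\varphi(s-E),\qquad f_E(s)=\varphi_E(s)e^{-it\sqrt s}\psi(\sqrt s/\lambda).
\]
Then $e^{-itP}\psi(P/\lambda)=\sum_E f_E(H)\varphi_E(H)$. There are $O(\lambda^2)$ nonzero terms, and all have $E\in[\lambda^2/5,5\lambda^2]$. For each of them, \eqref{comm} gives
\[
[f_E(H)\varphi_E(H),Q]=[f_E(H),Q]\,\Pi\,\varphi_E(H)+f_E(H)\,\Pi\,[\varphi_E(H),Q]=O(\lambda^{-\infty}).
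\]
By Lemma \ref{shell} and \eqref{inclusions}, modulo $O(\lambda^{-\infty})$ we have
\[
\one_{F'}f_E(H)\varphi_E(H)\one_F=\one_{F'}(1-Q)f_E(H)\varphi_E(H)\,Q\,\one_{F\cap\Sigma^+}=0.
\]
Summing over $E$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{chain}]
Let $m_j=\xi_{j+1}-\xi_j\in\Lambda^*$. Let $\pi_j$ be the orthogonal projection onto $W_j=\operatorname{span}(m_0,\dots,m_{j-1})$, with $W_0=\{0\}$, and put
\[
R_j=\big(|\pi_j\xi_j|^2+\nu_j^2\big)^{1/2}.
\]
For $i\leq j$ we have $(1-\pi_j)\xi_i=(1-\pi_j)\xi_j$. As both points lie in $\Sigma$,
\begin{equation}\label{energy}
\big||\pi_j\xi_i|^2+\nu_i^2-R_j^2\big|\leq2\omega\leq\omega^2.
\end{equation}
In particular $R_j\leq R_i+\omega$ whenever $i\leq j$ and $W_i=W_j$.

Suppose instead that $W_{j+1}\neq W_j$, and let $m'=(1-\pi_j)m_j$. Subtracting the conditions for the $j$-th and $(j+1)$-st points to lie in $\Sigma$ gives $|\xi_j\cdot m_j|\leq\omega(R_j+2\omega)$. Hence
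\[
|\xi_j\cdot m'|\leq2\omega(R_j+\omega).
\]
Choose a basis of $W_j$ among the $m_i$; it has at most $k-1$ elements. Together with $m_j$ it spans a parallelepiped of volume at most $\omega^{k-1}|m'|$. This volume is the length of a nonzero element of an exterior power of the lattice $\Lambda^*$, so it is at least some $c>0$. Thus $|m'|\geq c\,\omega^{1-k}$, and
\[
|\pi_{j+1}\xi_j|\leq R_j+|\xi_j\cdot m'|/|m'|\leq C\omega^k(R_j+\omega).
\]
It follows that $R_{j+1}+\omega\leq C\omega^k(R_j+\omega)$.

The space $W_j$ can grow at most $k$ times, and $R_0=\nu_0$. Therefore $R_J\leq C\omega^{k^2}(\omega+\nu_0)$. By \eqref{energy},
\[
|\xi_J-\xi_0|=|\pi_J(\xi_J-\xi_0)|\leq2R_J+\omega,
\]
and also $\nu_J\leq R_J$. This is the stated bound with $\nu_0$ in place of the minimum. Reversing the chain gives the bound with $\nu_J$.
\end{proof}

\section{Proof of the estimate for long times}

We now prove Proposition \ref{noreturn}. Put $h=1/\lambda$ and take $\chi\in C_0^\infty(\tM)$ equal to $1$ near $K$. It is enough to prove
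\begin{equation}\label{goal}
\chi\,e^{-itP}\psi(hP)\,\chi=O(h^\infty),\qquad T_0\leq t\leq h^{-L}.
\end{equation}
Indeed, negative times follow by taking adjoints. The operator in \eqref{goal} has polynomially bounded norm between any two Sobolev spaces, so the kernel bound follows by interpolation and Sobolev embedding.

Write covectors on $\R^k\times X$ as $\zeta=(\zeta',\zeta'')$. Let $\Phi$ be the time-one map of the unit speed geodesic flow on $T^*\tM\setminus0$. Distances in $T^*\tM$ are taken in a fixed $\Gamma$-invariant metric.

We use real symbols $b$ supported in $\{\frac14\leq|\zeta|\leq4\}$ whose derivatives of order $j$ are $O(h^{-j/3})$, uniformly on $\tM$. We quantize them by $\Op(b)=\sum_i\chi_i\Op_i^w(b)\chi_i$. Here $\sum\chi_i^2=1$ is a $\Gamma$-invariant partition subordinate to small charts, and $\Op_i^w$ is the semiclassical Weyl quantization on half-densities. Fix a cutoff $c_0=c_0(|\zeta|)\in[0,1]$, supported in $[\frac13,3]$ and equal to $1$ on $[\frac25,\frac52]$. We need the following standard facts; see \cite[Chapters 4, 11 and 14]{Zw}.

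\begin{enumerate}
\item[(a)] If $0\leq b\leq1$, then $\Op(b)$ is self-adjoint and $-o(1)\leq\Op(b)\leq1+o(1)$.

\item[(b)] The operator $\psi(hP)$ is pseudodifferential, with microsupport in $\{\frac12\leq|\zeta|\leq2\}$. In particular $\psi(hP)=\Op(c_0)\psi(hP)+O(h^\infty)$.

\item[(c)] If $b'=1$ on the $h^{1/3}$-neighborhood of $\supp c\cap\Phi(\supp b)$, then
\[
(1-\Op(b'))\Op(c)^je^{-iP}\Op(b)=O(h^\infty),\qquad j=1,2.
\]
If $\supp b$ lies over points at distance at least $2$ from $\supp\chi$, then $\chi e^{-isP}\Op(b)=O(h^\infty)$ for $0\leq s\leq1$.

\item[(d)] Let $\mathsf A$ be $h^2A$ or $v\cdot hD$, with principal symbol $\mathsf a=|\zeta''|^2$ or $v\cdot\zeta'$ respectively. If a half-line $I$ is at distance at least $h^{1/3}$ from $\mathsf a(\supp b)$, then $\one_I(\mathsf A)\Op(b)=O(h^\infty)$.
\end{enumerate}

Statement (c) is Egorov's theorem. For (d), invert $\mathsf A-s$ microlocally on $\supp b$ and integrate in $s$ over a contour separating $\mathsf a(\supp b)$ from $I$. All these constructions are local, and $\tM$ has bounded geometry. The estimates are therefore uniform on $\tM$, and uniform over bounded families of symbols.

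We split the initial data according to the size of $\zeta''$. Write $\chi c_0$ as a sum of a bounded number of symbols $a$, supported in $\supp(\chi c_0)$, each of one of two types:
\begin{align*}
\text{(I)}\quad&|\zeta''|\leq2h^{1/16}\ \text{ and }\ v\cdot\zeta'\geq\tfrac14\ \text{ on }\supp a,\ \text{ for some unit vector }v\in\R^k;\\
\text{(II)}\quad&|\zeta''|\geq h^{1/16}\ \text{ on }\supp a.
\end{align*}
If $X$ is a point, only the first type occurs. By (b), it suffices to prove that $\chi U(t)=O(h^\infty)$ for $T_0\leq t\leq h^{-L}$, where
\[
U(t)=e^{-itP}\psi(hP)\Op(a).
\]
According to the type of $a$, let $\mathcal G$ be the set
\[
\{\tfrac13\leq|\zeta|\leq3,\ v\cdot\zeta'\geq\tfrac18\}\qquad\text{or}\qquad\{\tfrac13\leq|\zeta|\leq3,\ |\zeta''|\geq\tfrac14h^{1/8}\}.
\]
The results of Section 3 keep the wave inside $\mathcal G$.

\begin{lemma}\label{stay}
There is a symbol $0\leq c\leq1$, supported in $\mathcal G$, such that
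\[
U(t)=\Op(c)U(t)+O(h^\infty),\qquad0\leq t\leq h^{-L}.
\]
\end{lemma}

\begin{proof}
We use Proposition \ref{confine} with $\delta=1/32$. For type (I) take
\[
F=\{\nu\leq3\lambda^{15/16},\ v\cdot\xi\geq\lambda/5\},\qquad F'=\{v\cdot\xi\leq\lambda/6\}.
\]
For type (II) take
\[
F=\{\nu\geq\tfrac12\lambda^{15/16}\},\qquad F'=\{\nu\leq\lambda^{7/8}\}.
\]
In both cases \eqref{apart} holds for large $\lambda$, and $\Op(a)=\one_F\Op(a)+O(h^\infty)$ by (d). Hence $\one_{F'}U(t)=O(h^\infty)$.

Let $c$ be $c_0$ times a cutoff, chosen so that $\supp c\subset\mathcal G$ and so that $c=c_0$ where $v\cdot\zeta'\geq\frac17$, respectively where $|\zeta''|\geq\frac12h^{1/8}$. By the adjoint of (d), $\Op(c_0-c)(1-\one_{F'})=O(h^\infty)$. The lemma now follows from (b).
\end{proof}

Define closed subsets of $\mathcal G$ by
\[
\Omega_0=\supp a,\qquad\Omega_{j+1}=\mathcal G\cap\Phi\big(\{w:\dist(w,\Omega_j)\leq3h^{1/3}\}\big).
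\]
By mollification we can choose a bounded family of symbols $0\leq b_j\leq1$ such that $b_j$ equals $1$ on the $h^{1/3}$-neighborhood of $\Omega_j$ and is supported in its $3h^{1/3}$-neighborhood. Put $B_j=\Op(b_j)$.

\begin{lemma}\label{follow}
$U(j)=B_j^2U(j)+O(h^\infty)$, uniformly for integers $0\leq j\leq h^{-L}$.
\end{lemma}

\begin{proof}
There are polynomially many steps, so we need cutoffs of norm at most $1$. By (a), the operators
\[
Q_j=1-B_j^2,\qquad\tilde C=1-(1-\Op(c))^2
\]
are contractions for small $h$. Lemma \ref{stay} gives $U(j+1)=\tilde Ce^{-iP}U(j)+O(h^\infty)$, and (c) gives $Q_{j+1}\tilde Ce^{-iP}B_j^2=O(h^\infty)$. Writing $U(j)=Q_jU(j)+B_j^2U(j)$, we get
\[
\|Q_{j+1}U(j+1)\|\leq\|Q_jU(j)\|+O(h^\infty),
\]
uniformly in $j$. Since $Q_0U(0)=O(h^\infty)$ by (b), the lemma follows by summation.
\end{proof}

It remains to locate the sets $\Omega_j$. This is the only place where we use the absence of flat planes in $X$.

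\begin{lemma}\label{escape}
There is a $j_0$, depending on $\chi$ but not on $h$ or $L$, with the following property. For small $h$ and all $j\geq j_0$, the set $\Omega_j$ lies over points at distance at least $3$ from $\supp\chi$.
\end{lemma}

\begin{proof}
Any point of $\Omega_j$ is the last term of a sequence $w_i=(z_i,x_i,\zeta_i',\zeta_i'')\in\mathcal G$, $0\leq i\leq j$, such that $w_0$ lies over $\supp\chi$ and
\begin{equation}\label{pseudo}
\dist(w_{i+1},\Phi(w_i))\leq Ch^{1/3}.
\end{equation}
The map $\Phi$ preserves $\zeta'$ and $|\zeta''|$. It adds $\zeta'/|\zeta|$ to $z$, and it moves $x$ a distance $|\zeta''|/|\zeta|$ along a geodesic of $X$.

For type (I), we have $v\cdot(z_{i+1}-z_i)\geq\frac1{24}-Ch^{1/3}$ at every step, and the claim follows.

For type (II), put $s_i=|\zeta_i''|/|\zeta_i|\in[\frac1{12}h^{1/8},1]$ and $R=2\delta_0+2$. We first show that
\begin{equation}\label{progress}
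d(x_0,x_j)\geq\frac1{R+1}\sum_{i<j}s_i-C.
\end{equation}
Divide the steps into consecutive blocks on each of which $\sum s_i\in[R,R+1]$, with an incomplete block left over at the end. Let $y_0=x_0,y_1,y_2,\dots$ be the points $x_i$ at the ends of the blocks. Two consecutive blocks contain $O(h^{-1/8})$ steps. By \eqref{pseudo}, each step makes an error $O(h^{1/3-1/8})$ in the unit covector $(x_i,\zeta_i''/|\zeta_i''|)$. The geodesic flow of $X$ is uniformly Lipschitz for times up to $2R+2$. So over two blocks the $x_i$ follow a geodesic up to an error $O(h^{1/12})$. Geodesics of $X$ are minimizing, and therefore
\begin{equation}\label{straight}
d(y_{m-1},y_{m+1})\geq\max\{d(y_{m-1},y_m),d(y_m,y_{m+1})\}+2\delta_0+1.
\end{equation}

We now use the usual local-to-global argument to see that $d(y_0,y_{m+1})\geq d(y_0,y_m)+1$. This is clear for $m=0$. By \eqref{four},
\begin{multline*}
d(y_0,y_m)+d(y_{m-1},y_{m+1})\\
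\leq\max\{d(y_0,y_{m-1})+d(y_m,y_{m+1}),\ d(y_0,y_{m+1})+d(y_{m-1},y_m)\}+2\delta_0.
\end{multline*}
The induction hypothesis and \eqref{straight} show that the maximum is not attained by the first term. The second term and \eqref{straight} then give the next step. This proves \eqref{progress}.

If $j\geq h^{-1/4}$, then $\sum s_i\geq\frac1{12}h^{-1/8}$, and the claim follows from \eqref{progress}. If $j<h^{-1/4}$, then $\zeta_i'=\zeta_0'+O(h^{1/12})$ and $|\zeta_i''|=|\zeta_0''|+O(h^{1/12})$ for all $i\leq j$. At least one of $|\zeta_0'|$ and $|\zeta_0''|$ exceeds $\frac15$. In the first case $|z_j-z_0|\gtrsim j$. In the second case $\sum s_i\gtrsim j$, and we use \eqref{progress} again.
\end{proof}

For $j_0\leq t\leq h^{-L}$, write $t=j+s$ with $j\in\Z$ and $0\leq s<1$. Lemmas \ref{follow} and \ref{escape} and statement (c) give
\[
\chi U(t)=\chi e^{-isP}B_j^2U(j)+O(h^\infty)=O(h^\infty).
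\]
This proves \eqref{goal}, and with it Proposition \ref{noreturn}.

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{spectral}]
Let $p,q$ lie in a compact set $K$, and take $T_0>\operatorname{diam}K$ as in Proposition \ref{noreturn}. Fix an even $\beta\in C_0^\infty(\R)$ equal to $1$ on $[-1,1]$. For $T\geq1$ put
\[
f_T(s)=\frac1\pi\int\beta(t/T)\,\frac{\sin\lambda t}{t}\,\cos(ts)\,dt.
\]
This is $\one_{[-\lambda,\lambda]}$ smoothed at scale $1/T$, so
\begin{equation}\label{smooth}
|f_T(s)-\one_{[0,\lambda]}(s)|\leq C_N(1+T|s-\lambda|)^{-N},\qquad s\geq0.
\end{equation}

Let $T=\lambda^L$ with $L$ large. Choose a Schwartz function $\rho\geq0$ with $\rho\geq1$ on $[-1,1]$ and $\supp\hat\rho\subset[-1,1]$. For $|\mu-\lambda|\leq1$, Proposition \ref{noreturn} and \eqref{crude} give
\begin{align*}
\one_{[\mu-1/T,\,\mu+1/T]}(P)(p,p)&\leq\big(\rho(T(\mu-P))\psi(P/\lambda)\big)(p,p)\\
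&=\frac1{2\pi T}\int\hat\rho(t/T)e^{it\mu}\big(e^{-itP}\psi(P/\lambda)\big)(p,p)\,dt\lesssim\frac{\lambda^n}T.
\end{align*}
We use this for the part of the spectrum within distance $1$ of $\lambda$, and \eqref{crude} for the rest. By \eqref{smooth} and the Cauchy--Schwarz inequality,
\[
e(\lambda;p,q)=f_T(P)(p,q)+O(\lambda^{n-L}).
\]

The integral defining $f_T-f_{T_0}$ involves only times $T_0\leq|t|\lesssim\lambda^L$. Hence the kernel of $\psi(P/\lambda)(f_T-f_{T_0})(P)$ is $O(\lambda^{-\infty})$ on $K\times K$, by Proposition \ref{noreturn}. By \eqref{smooth}, the function $(1-\psi(s/\lambda))(f_T-f_{T_0})(s)$ is $O((\lambda+s)^{-N})$ for every $N$, so it also contributes $O(\lambda^{-\infty})$. Since $L$ is arbitrary,
\begin{equation}\label{local}
e(\lambda;p,q)=\frac2\pi\int_0^\infty\beta(t/T_0)\,\frac{\sin\lambda t}t\,\cos(tP)(p,q)\,dt+O(\lambda^{-\infty}).
\end{equation}

Only bounded times occur in \eqref{local}. As $\tM$ has no conjugate points, the Hadamard parametrix is valid for these times (see \cite{Be} and \cite[Chapter 2]{So}):
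\[
\cos(tP)(p,q)=\pi^{-\frac{n-1}2}\sum_{j=0}^N4^{-j}u_j(p,q)\,|t|\,\chi_+^{j-\frac{n+1}2}(t^2-r^2)+R_N(t,p,q).
\]
Here $\chi_+^\alpha(s)=s_+^\alpha/\Gamma(\alpha+1)$. The remainder vanishes for $|t|<r$ and has as many bounded derivatives as we wish when $N$ is large. Its contribution to \eqref{local} is therefore smaller than any prescribed power of $\lambda$.

The Mehler--Sonine formula \cite[\S6.13]{Wa} states that
\[
\int_0^\infty\sin(\lambda t)\,\chi_+^{-\mu-\frac12}(t^2-r^2)\,dt=\frac{\sqrt\pi}2\Big(\frac\lambda{2r}\Big)^\mu J_\mu(\lambda r)
\]
for $|\mu|<\frac12$. By analytic continuation it holds for all $\mu$ as an oscillatory integral. Inserting the factor $\beta(t/T_0)$ changes the integral by $O(\lambda^{-\infty})$, as one sees by integrating by parts. Taking $\mu=\frac n2-j$ yields \eqref{expansion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\ell\in\Lambda\setminus\{0\}$ and put $r=|\ell|$. For $m=1,2$ let
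\[
I_m(\lambda)=\int_{M_0}e(\lambda;p+m\ell,p)\,dp.
\]
The geodesic joining $p+m\ell$ to $p=(z,x)$ lies in $\R^k\times\{x\}$. The coefficient $u_0$ depends only on the $X$-components of its arguments. Along this geodesic it therefore equals $1$, and its Laplacian equals $\frac16\operatorname{Scal}(p)$. By \eqref{transport} and the periodicity of $V$,
\[
u_1(p+m\ell,p)=\frac16\operatorname{Scal}(p)-\int_0^1V(p+s\ell)\,ds,
\]
which does not depend on $m$. Let $\kappa$ be its mean over $M_0$. Theorem \ref{spectral} gives
\[
I_m(\lambda)=\frac{\operatorname{vol}(M)}{(2\pi)^{n/2}}\Big(\frac\lambda{mr}\Big)^{\frac n2}\Big(J_{\frac n2}(\lambda mr)+\frac{\kappa mr}{2\lambda}J_{\frac n2-1}(\lambda mr)+O(\lambda^{-5/2})\Big).
\]
Recall that
\[
J_\mu(s)=\Big(\frac2{\pi s}\Big)^{1/2}\Big(\cos\Big(s-\frac{\mu\pi}2-\frac\pi4+\frac{4\mu^2-1}{8s}\Big)+O(s^{-2})\Big).
\]
It follows that
\[
I_m(\lambda)=c_m\lambda^{\frac{n-1}2}\big(\sin\phi_m(\lambda)+O(\lambda^{-2})\big),
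\]
where $c_m>0$ and
\[
\phi_m(\lambda)=\lambda mr-\frac{(n-1)\pi}4+\frac{\kappa mr}{2\lambda}+\frac{n^2-1}{8\lambda mr}.
\]

Suppose that $\lambda^2\notin\sigma(H)$. By Lemma \ref{trace}, $I_1(\lambda)=I_2(\lambda)=0$, so both $\phi_1$ and $\phi_2$ lie within $O(\lambda^{-2})$ of $\pi\Z$. The same is then true of
\[
2\phi_1(\lambda)-\phi_2(\lambda)=-\frac{(n-1)\pi}4+\frac{3(n^2-1)}{16\lambda r}.
\]
But $n\geq2$, so for large $\lambda$ the right side is at distance at least $c/\lambda$ from $\pi\Z$, with $c>0$. Hence $\lambda$ is bounded, and the theorem follows.
\end{proof}

\end{document}
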